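\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Bcal}{{\mathcal B}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\Dcal}{{\mathcal D}}
\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\Kcal}{{\mathcal K}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Mcal}{{\mathcal M}}
\newcommand{\Ncal}{{\mathcal N}}
\newcommand{\Tcal}{{\mathcal T}}
\newcommand{\Wcal}{{\mathcal W}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\gfrak}{{\mathfrak g}}
\newcommand{\bfrak}{{\mathfrak b}}
\newcommand{\nfrak}{{\mathfrak n}}
\newcommand{\B}{{\mathrm B}}
\newcommand{\pt}{{\mathrm{pt}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\aff}{{\mathrm{aff}}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\mk}{{\mathrm{mk}}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\FI}{{\mathrm{FI}}}
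\newcommand{\Fin}{{\mathrm{Fin}}}
\newcommand{\Cob}{{\mathrm{Cob}}}
\newcommand{\Corr}{{\mathrm{Corr}}}
\newcommand{\IndCoh}{{\mathrm{IndCoh}}}
\newcommand{\QCoh}{{\mathrm{QCoh}}}
\newcommand{\Mod}{{\mathrm{Mod}}}
\renewcommand{\Pr}{{\mathrm{Pr}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kar}{Kar}
\DeclareMathOperator{\Mk}{Mk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
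\newtheorem{construction}[subsection]{Construction}
\newtheorem{definition}[subsection]{Definition}

\title{The Betti Langlands field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a fully extended topological field theory, valued in presentable linear $(\infty,3)$-categories, which attaches to a surface the spectral category of the Betti geometric Langlands correspondence and to the circle the modules over the affine Hecke category. This solves, in the presentable setting, a problem of Ben-Zvi and Nadler. More generally, every singular support condition in the coadjoint representation defines a field theory valued in Stefanich's categorification of ind-coherent sheaves, and we show that it descends to ordinary linear higher categories exactly when the condition is nilpotent. The same criterion singles out the spherical varieties among boundary conditions.
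\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic zero, and for each compact manifold $M$ let $\Loc(M) = \Maps(M, \B G)$ be the derived stack of $G$-local systems on $M$. For a closed surface $\Sigma$, the spectral side of the Betti geometric Langlands correspondence is the full subcategory
\[
\IndCoh_\Ncal(\Loc(\Sigma)) \subseteq \IndCoh(\Loc(\Sigma))
\]
of sheaves whose singular support \cite{AG} lies in the nilpotent cone $\Ncal \subseteq \gfrak^*$.

Following Kapustin and Witten \cite{KW}, one expects these categories to be the values on surfaces of a four dimensional topological field theory. In mathematical terms, there should be a symmetric monoidal functor on the $(\infty,3)$-category of cobordisms $3\Cob$ which attaches a vector space to a $3$-manifold, the above category to a surface, a $2$-category to the circle and a $3$-category to the point.

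Such a functor is known at the two extremes of the range of singular supports. For $\QCoh(\Loc(\Sigma))$ it comes from the K\"unneth formulas of \cite{BZFN}. For the whole of $\IndCoh(\Loc(\Sigma))$ it was constructed by Stefanich in \cite{Categorification}, at the price of replacing the target $3\Pr_k$ of presentable $k$-linear $3$-categories by a larger one $3\Pr_{\IndCoh}$. Neither extreme is the category which occurs in the Langlands correspondence for a nonabelian group. For that category, Ben-Zvi and Nadler proved a formula for gluing along circles in \cite{Gluing}, extending their work with Preygel \cite{BZNP}. In the introduction to \cite{Gluing} they pose the problem of constructing the fully extended theory, and in particular of finding its value on the point. Its expected values on the circle and the point are discussed in \cite{Betti}.

One obstacle is that a sum of nilpotent elements need not be nilpotent. The nilpotent categories are therefore not closed under tensor products, and the construction of field theories from sheaf theories does not apply to them directly. The purpose of this paper is to solve the problem nonetheless, and to do so with target $3\Pr_k$.

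\subsection*{The nilpotent field theory}

Fix a Borel subgroup $B \subseteq G$, and write $G/G$ and $B/B$ for the adjoint quotients. Consider the algebras
\[
\HH = 2\IndCoh(B \backslash G/B), \qquad \Hcal_\aff = \IndCoh(B/B \times_{G/G} B/B)
\]
under convolution. The first is a monoidal $2$-category, which categorifies the finite Hecke category. The second is the affine Hecke category in its spectral form. Our main result is the following:

\begin{theorem}\label{theo main}
There is a symmetric monoidal functor $Z_G : 3\Cob \rightarrow 3\Pr_k$ on unoriented cobordisms with the following values:
\begin{enumerate}[\normalfont (1)]
\item $Z_G(\pt) = \Mod_{\HH}(2\Pr_k)$.
\item $Z_G(S^1) = \Mod_{\Hcal_\aff}(\Pr_k)$.
\item $Z_G(\Sigma) = \IndCoh_\Ncal(\Loc(\Sigma))$ for every closed surface $\Sigma$.
\item For a closed connected $3$-manifold $M$, the complex $Z_G(M)$ is the local cohomology of $R\Gamma(\Loc(M), \omega)$ with respect to the augmentation ideal of $\Sym(\gfrak[-2])^G$.
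\end{enumerate}
\end{theorem}

The proof does not use the cobordism hypothesis. Let $\check G$ be the complex reductive group dual to $G$. Items (3) and (2) admit automorphic descriptions, by the Betti geometric Langlands equivalence \cite{GLC} and its tame local counterpart \cite{DT} respectively. Substituting them gives:

\begin{corollary}
There is a fully extended topological field theory $3\Cob \rightarrow 3\Pr_k$ whose value on the surface underlying a smooth projective complex curve $C$ is the automorphic category $\operatorname{Shv}_{\mathrm{Nilp}}(\operatorname{Bun}_{\check G}(C))$, and whose value on the circle is the $2$-category of modules over the universal monodromic affine Hecke category of $\check G$.
\end{corollary}

Throughout we work with presentable categories, and not with their small subcategories of coherent objects. We make no claim about four dimensional cobordisms.

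\subsection*{A characterization of the nilpotent cone}

Let $\chi : 3\Cob \rightarrow 3\Pr_{\IndCoh}$ be the theory of \cite{Categorification} corollary 1.4. Its target receives an extension of scalars functor from $3\Pr_k$. We will impose an arbitrary singular support condition on $\chi$, and then determine when the larger target can be dispensed with.

\begin{theorem}\label{theo lambda}
For every closed conical $G$-invariant subset $\Lambda \subseteq \gfrak^*$ there is a symmetric monoidal functor $\chi_\Lambda : 3\Cob \rightarrow 3\Pr_{\IndCoh}$ such that $\chi_\Lambda(\Sigma) = \IndCoh_\Lambda(\Loc(\Sigma))$ for every closed surface $\Sigma$. The following are equivalent:
\begin{enumerate}[\normalfont (1)]
\item $\Lambda \subseteq \Ncal$.
\item $\chi_\Lambda$ arises by extension of scalars from a symmetric monoidal functor $3\Cob \rightarrow 3\Pr_k$.
\item $\chi_\Lambda(S^1)$ belongs to the full subcategory $2\Pr_k \subseteq 2\Pr_{\IndCoh}$.
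\end{enumerate}
\end{theorem}

In \cite{AG} the nilpotent cone is shown to be the smallest condition compatible with Eisenstein series. Theorem \ref{theo lambda} shows that it is also the largest one for which $\chi_\Lambda$ is an ordinary field theory. The closures of nilpotent orbits give further theories valued in $3\Pr_k$, whose values on surfaces are the steps of the Arthur filtration.

Behind theorem \ref{theo lambda} is an exact criterion for the K\"unneth formula for ind-coherent sheaves of categories:

\begin{theorem}\label{theo kunneth}
Let $F = U/H$ be the quotient of a smooth variety by an affine algebraic group. The following are equivalent:
\begin{enumerate}[\normalfont (1)]
\item $H$ has finitely many orbits on $U$.
\item The functor $2\IndCoh(F) \otimes 2\IndCoh(S) \rightarrow 2\IndCoh(F \times S)$ is an equivalence for every quotient stack $S$.
\item This functor is an equivalence for $S = F$.
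\end{enumerate}
\end{theorem}

A smooth $G$-variety $U$ defines a boundary condition for $\chi$, by which we mean a morphism $1 \rightarrow \chi(\pt)$, and hence by projection a boundary condition for $\chi_\Ncal$. The class of varieties on which relative Langlands duality \cite{BZSV} is based now receives a field theoretic description:

\begin{corollary}\label{coro spherical}
The boundary condition for $\chi_\Ncal$ attached to a smooth $G$-variety $U$ arises by extension of scalars from an object of $Z_G(\pt)$ if and only if $U$ is spherical. In that case the object is the $\HH$-module $2\IndCoh(U/B)$.
\end{corollary}

\subsection*{Method and earlier work}

In section \ref{section localization} we show that a fully extended theory can be cut down by an idempotent in the category which it attaches to $S^2$. That nilpotent singular support is a localization with respect to local operators is an idea of Elliott and Yoo \cite{EY}, building on the description of singular support by Hecke functors in \cite{AG}; see \cite{Beraldo} for a related study of the spherical category. Our contribution there is to carry out the localization coherently on all cobordisms.

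Sections \ref{section generators} and \ref{section kunneth} concern $2\IndCoh$. The singular support computation in proposition \ref{prop generation} is a variant of those in \cite{BZNP, Gluing}. The principle that a proper map generates the sheaves of categories supported on its conormal is due to Arinkin, whose theory is recalled in \cite{DT}.

In section \ref{section construction} we show that the boundary condition $\B B \rightarrow \B G$ generates $\chi_\Ncal(\pt)$, by propagating a monadicity statement from $3$-cells down to $1$-cells. The argument resembles the condensations of \cite{GJF}, and the conclusion is an analog of the highest weight theorems proved in \cite{BZGO} and announced in \cite{Potent}. Since $B \backslash G/B$ has finitely many points, theorem \ref{theo kunneth} then allows us to descend to $3\Pr_k$.

\subsection{Conventions and notation}\label{section conventions}

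From now on we drop the prefix $\infty$ when speaking of categories and $n$-categories. Stacks are derived, and varieties are irreducible. We write $n\Pr_k$ for the $(n+1)$-category of presentable stable $k$-linear $n$-categories, and follow \cite{Pres} in matters of size. We write $\Omega$ for endomorphisms of the unit. Any two objects are considered to be parallel cells, and the dimension of a cell is always counted in the ambient $4$-category.

Let $\Ccal$ be the category of quotient stacks $U/H$, where $U$ is a separated derived scheme almost of finite type over $k$ and $H$ is an affine algebraic group. It has finite limits, and its objects have affine diagonal. All our stacks belong to $\Ccal$. We regard $\IndCoh$, with the operations $f^!$ and $f_*$, as a six-functor formalism on $\Ccal$. It satisfies $\IndCoh(S) \otimes \IndCoh(S') = \IndCoh(S \times S')$, see \cite{DG}.

Let $\Tcal = 3\Pr_{\IndCoh}$ and $\Wcal = 2\Pr_{\IndCoh} = \Omega \Tcal$ be the outputs of \cite{Categorification} theorem 1.5. We use the following facts, which come from that theorem together with construction 3.4 and proposition 4.7 of the same paper.
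\begin{enumerate}[\normalfont (a)]
\item $\Tcal$ is a presentable symmetric monoidal $4$-category with $\Omega^2 \Tcal = \Pr_k$. In particular $\Tcal$ and its iterated Homs have small colimits, and compositions and tensor products preserve colimits in each variable.
\item There is a symmetric monoidal functor $3\Corr(\Ccal) \rightarrow \Tcal$, which we denote on cells of all dimensions by $Y \mapsto [Y]$. The theory $\chi$ is given by $W \mapsto [\Loc(W)]$. For a $1$-cell or $2$-cell of $3\Corr(\Ccal)$, the reversed span is both a left and a right adjoint \cite{Haugseng}.
\item Let $K(S)$ be the $2$-category with an object $[Y]$ for each stack $Y$ over $S$, with $\Hom([Y], [Y']) = \IndCoh(Y \times_S Y')$ and composition given by convolution. Then $2\IndCoh(S)$ is the $2$-category of $\Pr_k$-valued presheaves on $K(S)$. The Hom in $\Tcal$ between two $1$-cells given by stacks $Y, Y'$ over $S$ is $2\IndCoh(Y \times_S Y')$.
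\item Extension of scalars is a colimit preserving symmetric monoidal functor $\beta : 3\Pr_k \rightarrow \Tcal$. The induced functor $2\Pr_k \rightarrow \Wcal$, also denoted by $\beta$, is fully faithful. Its right adjoint $\Gamma = \Hom(1, -)$ is $2\Pr_k$-linear and preserves colimits. The objects $[S]$ are self dual and generate $\Wcal$ over $2\Pr_k$, and $\Gamma[S] = 2\IndCoh(S)$.
\end{enumerate}
An object of $\Wcal$ is called \emph{ordinary} if it lies in the image of $2\Pr_k$. Retracts of ordinary objects are ordinary.

\section{Localization of field theories}\label{section localization}

In this section we cut down a field theory by an idempotent. The only property of $\Tcal$ which is used is (a). We first describe the effect of the procedure on a single cell.

\begin{definition}
Let $x$ be a cell of $\Tcal$ of dimension at most $2$, and let $1_x$ be its iterated identity $3$-cell. A \emph{projector} on $x$ is a $4$-cell $\varepsilon : e \rightarrow 1_x$ such that $e \circ \varepsilon$ and $\varepsilon \circ e$ are invertible.

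Let $t$ be parallel to $x$, and let $y$ be a cell of dimension at most $3$ belonging to $\Hom(t, x)$ or $\Hom(x, t)$. Whiskering $\varepsilon$ with $y$ gives a $4$-cell $\varepsilon_y : e_y \rightarrow 1_y$, where $1_y$ means $y$ if $y$ has dimension $3$. We say that $y$ is \emph{supported} if $\varepsilon_y$ is invertible.
\end{definition}

If $y$ has dimension at most $2$ then $\varepsilon_y$ is a projector on $y$, and $y$ is supported if and only if its identity is. For a composite $y_1 y_2$ formed inside $\Hom(t, x)$, the interchange law shows that $\varepsilon_{y_1 y_2}$ may be obtained by whiskering either $\varepsilon_{y_1}$ or $\varepsilon_{y_2}$. Hence a composite is supported as soon as one of its factors is. In particular, a cell is supported if its source or target in $\Hom(t,x)$ is.

\begin{definition}
We define \emph{$e$-parts} by descending induction on dimension. The $e$-part of a $3$-cell $y$ as above is $e_y$, with structure map $\varepsilon_y$. If $y$ has dimension at most $2$ and carries a projector, an $e$-part of $y$ is a cell $y'$ together with maps $\iota : y' \rightarrow y$ and $\rho : y \rightarrow y'$ such that $\rho \iota = \id_{y'}$ and $\iota \rho$ is an $e$-part of $\id_y$. Its structure map is $\iota$.
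\end{definition}

\begin{proposition}\label{prop parts}
Let $x'$ be an $e$-part of $x$ and let $t$ be parallel to $x$. Then the functors
\[
\iota \circ - : \Hom(t, x') \rightarrow \Hom(t, x), \qquad - \circ \rho : \Hom(x', t) \rightarrow \Hom(x, t)
\]
are fully faithful, and their images consist of the supported objects. If $x$ has dimension at most $1$ then $\rho$ is left adjoint to $\iota$.
\end{proposition}
\begin{proof}
We treat the first functor, the second being symmetric. We claim that an $e$-part $y'$ of a cell $y$ in $\Hom(t, x)$ is supported, and that its structure map is invertible if $y$ is supported. For $3$-cells this follows from the definition of a projector. In lower dimensions we argue by descending induction. The cell $\id_{y'} = \rho (\iota \rho) \iota$ has a supported factor, so $y'$ is supported. If $y$ is supported then so is $\id_y$, whence $\iota \rho = \id_y$ and $\iota$ is invertible.

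Now let $E = \iota \rho \in \End(x)$. For every object $f$ of $\Hom(t, x)$, whiskering exhibits $Ef$ as an $e$-part of $f$. By the claim, $\iota g = E \iota g$ is supported for all $g$, and the natural map $Ef \rightarrow f$ is invertible for supported $f$. So composition with $\iota$ and with $\rho$ give inverse equivalences between $\Hom(t, x')$ and the full subcategory on the supported objects.

Assume that $x$ has dimension at most $1$, so that we also have a retraction $\id_x \rightarrow E$. If $g$ is supported then so is every object of $\Hom(f, g)$. By what was just proved, applied to the $e$-part $Ef$ of $f$, the map $\Hom(Ef, g) \rightarrow \Hom(f, g)$ is an equivalence. As this holds for all $t$, the cell $\id_x \rightarrow E$ is the unit of an adjunction.
\end{proof}

It follows that $e$-parts are unique. To produce them coherently we use functors which fail to preserve identities. We view $n$-categories as simplicial objects in $(n-1)$-categories, and define a \emph{semifunctor} to be a map of the underlying semisimplicial objects. The following is classical for ordinary categories \cite{Hayashi}.

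\begin{proposition}\label{prop semifunctor}
Let $f : \Kcal \rightarrow \Lcal$ be a semifunctor of $n$-categories, and assume that the category underlying $\Lcal$ is idempotent complete. Then there is a functor $f^\flat : \Kcal \rightarrow \Lcal$ such that $f^\flat(x)$ is a retract of $f(x)$ splitting $f(\id_x)$, and which acts on Homs by $y \mapsto \rho f(y) \iota$. The construction is natural with respect to functors in $\Kcal$ and in $\Lcal$.
\end{proposition}
\begin{proof}
Let $\Kcal^+$ be the left Kan extension to $\Delta^\op$ of the semisimplicial object underlying $\Kcal$, so that $\Kcal^+_p = \coprod_{[p] \twoheadrightarrow [q]} \Kcal_q$. This is a Segal object. It has the same anima of objects as $\Kcal$, and its Homs are obtained from those of $\Kcal$ by adjoining new identities as a disjoint summand. The semifunctor $f$ is the same as a functor $\Kcal^+ \rightarrow \Lcal$.

The old identity of an object $x$ is a coherent idempotent in $\Kcal^+$. Write $\Kar$ for the closure under retracts in the enriched presheaf category, and let $\Kcal^\flat \subseteq \Kar(\Kcal^+)$ be the full subcategory on the splittings of these idempotents. Composition with old identities maps $\Hom_{\Kcal^+}(x, y)$ into the summand $\Hom_\Kcal(x, y)$ and is the identity there. Hence the counit $\Kcal^+ \rightarrow \Kcal$ induces an equivalence $\Kcal^\flat = \Kcal$. We let $f^\flat$ be the composite $\Kcal = \Kcal^\flat \rightarrow \Kar(\Kcal^+) \rightarrow \Kar(\Lcal) = \Lcal$. Each of these steps is natural.
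\end{proof}

\begin{notation}\label{notation insertion}
Let $Z : 3\Cob \rightarrow \Tcal$ be a symmetric monoidal functor. The category $\Acal = Z(S^2)$ has a product $*$ given by the three dimensional pair of pants, with unit $1 = Z(D^3)$. We fix a morphism $\varepsilon : e \rightarrow 1$ in $\Acal$ such that $e * \varepsilon$ is invertible, and which is isomorphic in $\Acal_{/1}$ to its image under a reflection of $S^2$.

Let $W : \Sigma \rightarrow \Sigma'$ be a $3$-cell of $3\Cob$, and let $J$ be a finite family of disjoint parametrized closed balls in the interior of $W$. Removing their interiors gives a cobordism $(J \times S^2) \sqcup \Sigma \rightarrow \Sigma'$, and so a functor $\Acal^{\otimes J} \rightarrow \Hom(Z(\Sigma), Z(\Sigma'))$. We denote by $Z(W; J)$ its value on $e^{\otimes J}$. For $J' \subseteq J$, the morphism $\varepsilon$ induces a map $Z(W; J) \rightarrow Z(W; J')$.
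\end{notation}

\begin{remark}\label{remark forget}
This map is invertible if $J'$ meets every component of $W$ which $J$ meets. Indeed, two balls in the same component lie in a larger ball disjoint from all the others, so forgetting one of them is induced by $e * \varepsilon$, up to reflections.

In particular, let $M$ be a cell of $3\Cob$ of dimension at most $2$. Placing one ball in each component of $1_M$ defines a projector on $Z(M)$, which does not depend on the position of the balls up to isomorphism. For a $3$-cell $W$, by the $e$-part of $Z(W)$ we will mean $Z(W; J)$ for a family $J$ with one ball in each component.
\end{remark}

\begin{theorem}\label{theo localization}
In the situation of notation \ref{notation insertion} there is a symmetric monoidal functor $Z_e : 3\Cob \rightarrow \Tcal$ with the following properties:
\begin{enumerate}[\normalfont (1)]
\item For every closed manifold $M$ of dimension at most $2$, the cell $Z_e(M)$ is an $e$-part of $Z(M)$, compatibly with disjoint unions.
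\item For every cobordism $W$ between closed manifolds we have $Z_e(W) = \rho \circ Z(W)' \circ \iota$, where $Z(W)'$ is an $e$-part of $Z(W)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first organize the cells $Z(W; J)$ into a functor. The category $\FI$ of finite sets and injections is the free symmetric monoidal category on an object with a map from the unit. The ball $\emptyset \rightarrow S^2$ therefore defines a symmetric monoidal functor $\FI \rightarrow \Omega^2 3\Cob$, and by composition with $Z$ one into $\Pr_k$. By \cite{Categorification} corollary 2.4, the categories of maps between parallel $1$-cells in $3\Cob$ and in $\Tcal$ become $\FI$-modules, compatibly with all the structure. Enrichment of modules is lax symmetric monoidal \cite{Pres}, so $Z$ becomes a symmetric monoidal functor of $3$-categories enriched in presheaves on $\FI$. The presheaf attached to parallel $2$-cells $\Sigma, \Sigma'$ of $3\Cob$ is
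\[
J \mapsto \Maps((J \times S^2) \sqcup \Sigma, \Sigma').
\]
The one attached to parallel $2$-cells of $\Tcal$ with Hom category $\Dcal$ is $J \mapsto \Maps(\Acal^{\otimes J}, \Dcal)$, the anima of colimit preserving $k$-linear functors.

Passage to the category of elements, viewed as a left fibration over $\FI^\op$, is a lax symmetric monoidal functor from presheaves on $\FI$ to categories. Changing enrichment along it we obtain a symmetric monoidal $4$-category $3\Cob^\mk$. Its $3$-cells are the pairs $(W, J)$ and its $4$-cells forget balls. Filling in the balls gives a symmetric monoidal functor $3\Cob^\mk \rightarrow 3\Cob$.

Consider next the symmetric monoidal category of pairs $(\Dcal, d)$ with $d \in \Dcal$, where a morphism $(\Dcal, d) \rightarrow (\Dcal', d')$ consists of a functor $g$ and a map $d' \rightarrow g(d)$. The morphism $\varepsilon$ is a map from the unit to $(\Acal, e)$, so it lifts $J \mapsto \Acal^{\otimes J}$ to a symmetric monoidal functor from $\FI$ to pairs. Consequently $(J, g) \mapsto g(e^{\otimes J})$ is a lax symmetric monoidal natural transformation from the category of elements of $J \mapsto \Maps(\Acal^{\otimes J}, \Dcal)$ to $\Dcal$. This yields a symmetric monoidal functor
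\[
3\Cob^\mk \rightarrow \Tcal, \qquad (W, J) \mapsto Z(W; J),
\]
which agrees with $Z$ on cells of dimension at most $2$.

We now show that the choice of balls is immaterial. For a connected $3$-manifold $V$ without boundary, let $\Mk(V)$ be the category of nonempty families of balls in $V$. Its geometric realization is the colimit of $\Emb(J \times D^3, V)$ over nonempty $J$ in $\FI^\op$. We claim that it is contractible.

Let $Q \subset V$ be finite and nonempty. Enlarging a puncture gives an embedding $(V \setminus Q) \sqcup D^3 \rightarrow V \setminus Q$ whose restriction $\sigma$ to the first summand is isotopic to the identity. The natural maps $\sigma(J) \leftarrow \sigma(J) \sqcup \{D^3\} \rightarrow \{D^3\}$ then contract $\Mk(V \setminus Q)$. As $q$ ranges over $V$, the open sets $\Emb(J \times D^3, V \setminus \{q\})$ cover $\Emb(J \times D^3, V)$, and their finite intersections are the spaces $\Emb(J \times D^3, V \setminus Q)$. Hence $|\Mk(V)| = \colim_Q |\Mk(V \setminus Q)|$. The poset of the sets $Q$ under reverse inclusion is cofiltered, and the claim follows.

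Encode the symmetric monoidal $3$-category $3\Cob$ as a functor $\Bcal$ on $\Fin_* \times (\Delta^\op)^3$, whose value $\Bcal_{m;p,q,r}$ is the anima of $m$-tuples of $p \times q \times r$ grids of $3$-cells. Here $p, q, r$ refer to composition along cells of dimension $0, 1, 2$ respectively. Define $\Tcal_{m;p,q,r}$ in the same way. For $3\Cob^\mk$ we get categories, whose morphisms are given by $4$-cells. Let $\Bcal^\circ_{m;p,q,r}$ be the full subcategory on those grids in which each component of each $3$-cell contains a ball. These subcategories are preserved by the maps in $\Fin_*$ and by all face maps, although not by degeneracies.

By isotopy extension, the fibers of $\Bcal^\circ_{m;p,q,r} \rightarrow \Bcal_{m;p,q,r}$ are products of categories $\Mk(V)$. Hence $|\Bcal^\circ_{m;p,q,r}| = \Bcal_{m;p,q,r}$. By remark \ref{remark forget}, every morphism of $\Bcal^\circ_{m;p,q,r}$ becomes invertible in $\Tcal$. We obtain maps
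\[
\Bcal_{m;p,q,r} \rightarrow \Tcal_{m;p,q,r}
\]
which are natural for $\Fin_*$ and for face maps. They agree with $Z$ on cells of dimension at most $2$, and send a $3$-cell $W$ to the $e$-part of $Z(W)$.

It remains to restore the degeneracies, which we do by three applications of proposition \ref{prop semifunctor}. For fixed $(m, p, q)$ we have a semifunctor of categories in the variable $r$. Its target lies over an anima, with fibers which are products of iterated Homs of $\Tcal$, so it is idempotent complete. We replace the semifunctor by the associated functor, naturally in $(m, p, q)$. This replaces the value on each $2$-cell $\Sigma$ by the splitting of the $e$-part of $\id_{Z(\Sigma)}$, which is an $e$-part of $Z(\Sigma)$.

For fixed $(m, p)$ we now have a semifunctor of $2$-categories. The second application replaces the value on each $1$-cell $C$ by the splitting of the value on $\id_C$, which is an $e$-part of $Z(C)$. For fixed $m$ we then have a semifunctor of $3$-categories, and the third application does the same for objects.

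The result is natural in $m$, so it is a symmetric monoidal functor. The projectors on empty cells are trivial, and hence the value on a closed manifold is not changed by the later applications. Properties (1) and (2) now follow from the description of $f^\flat$.
\end{proof}

\section{Generators of \texorpdfstring{$2\IndCoh(S)$}{2IndCoh(S)}}\label{section generators}

This section provides our tools for showing that one cell is generated by another. We work in $2$-categories whose Homs have small colimits preserved by composition. A functor between these is called \emph{continuous} if it preserves colimits in Homs. For higher categories these notions refer to the underlying $2$-categories.

\begin{definition}
A morphism $u : x \rightarrow y$ is \emph{monadic} if it has a left adjoint $u^L$ and the augmented bar construction $|(u^L u)^{\bullet + 1}| \rightarrow \id_x$ is invertible.
\end{definition}

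The bar construction becomes split after composing with $u$. So a morphism $u$ with a left adjoint is monadic as soon as $u \circ -$ is conservative on $\End(x)$. In that case $u \circ -$ is conservative on $\Hom(t, x)$ for every $t$, and by \cite{HA} theorem 4.7.3.5 it identifies $\Hom(t, x)$ with the category of modules over the monad $u u^L$ in $\Hom(t, y)$. In particular, $x$ is determined by $y$ and this monad. Continuous functors preserve monadic morphisms.

\begin{proposition}\label{prop monadic test}
Let $u : x \rightarrow y$ be monadic, and let $\alpha : \Phi \rightarrow \Psi$ be a natural transformation of continuous functors. If $\alpha_y$ is invertible then so is $\alpha_x$.
\end{proposition}
\begin{proof}
After applying $\Hom(t, -)$, the morphism $\alpha_x$ becomes a functor between two categories which are monadic over the same category. By naturality it commutes with the forgetful functors and with their left adjoints. It is then an equivalence by \cite{HA} corollary 4.7.3.16.
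\end{proof}

\begin{proposition}\label{prop ladder}
Let $x$ be a cell of $\Tcal$ of dimension at most $1$, equipped with a projector and an $e$-part $\iota : x' \rightarrow x$, and let $E = \iota \rho$. Let $u : x \rightarrow y$ be a morphism with a left adjoint. Assume given $v : y \rightarrow x$ and $\theta : \id_x \rightarrow vu$ such that the composite $E \rightarrow \id_x \rightarrow vu$ is monadic in $\End(x)$. Then $u \iota$ is monadic.
\end{proposition}
\begin{proof}
By proposition \ref{prop parts}, $u \iota$ has the left adjoint $\rho u^L$, and it suffices to show that $u \circ -$ is conservative on supported objects of $\Hom(t, x)$. Let $\phi : f \rightarrow g$ be a map between such objects with $u \phi$ invertible. It induces a natural transformation between the continuous functors $- \circ f$ and $- \circ g$ from $\End(x)$ to $\Hom(t, x)$. This is invertible at $vu$, and hence at $E$ by proposition \ref{prop monadic test}. Since $f$ and $g$ are supported we have $E \phi = \phi$, so $\phi$ is invertible.
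\end{proof}

\begin{remark}\label{remark generated}
For a full subcategory $K_0 \subseteq K(S)$, let $\langle K_0 \rangle \subseteq 2\IndCoh(S)$ be its closure under colimits and tensors by $\Pr_k$. Left Kan extension identifies it with the presheaves on $K_0$, and restriction provides a continuous right adjoint to its inclusion. Applying proposition \ref{prop monadic test} to the counit, we see that if $x \rightarrow y$ is monadic and $y \in \langle K_0 \rangle$ then $x \in \langle K_0 \rangle$.
\end{remark}

We now recall what we need about singular support. A schematic map $f : Q \rightarrow R$ of quasi-smooth stacks induces a map $\Sing(f) : \Sing(R) \times_R Q \rightarrow \Sing(Q)$. Given closed conical subsets $C \subseteq \Sing(Q)$ and $D \subseteq \Sing(R)$, let $f_* C$ be the projection of $\Sing(f)^{-1}(C)$ to $\Sing(R)$, and let $f^! D$ be the image of $D \times_R Q$. The following is proved in \cite{AG}; see proposition 7.1.3, section 7.6, theorem 7.8.2, and section 8.4 for stacks.
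\begin{enumerate}[\normalfont (i)]
\item If $f$ is affine and quasi-smooth, each of $f^*$ and $f^!$ carries $\IndCoh_D(R)$ to a class of objects which generates $\IndCoh_{f^! D}(Q)$ under colimits.
\item If $f$ is proper, $f_*$ carries $\IndCoh_C(Q)$ to a class of objects which generates $\IndCoh_{f_* C}(R)$ under colimits.
\end{enumerate}

\begin{notation}
Let $S$ be a smooth stack. We write $T^* S$ for the classical stack with fibers $H^0(\mathbb{L}_{S,s})$. For a smooth stack $Y$ over $S$, let $\nu(Y) \subseteq T^* S$ be the set of covectors which pull back to zero at some point of $Y$. It is closed if $Y \rightarrow S$ is proper.

If $Y_0, Y_1$ are smooth stacks over $S$ then $Y_0 \times_S Y_1$ is quasi-smooth. The fiber of $\Sing(Y_0 \times_S Y_1)$ at $(y_0, y_1)$ consists of the covectors $\xi$ on $S$ which pull back to zero at both $y_0$ and $y_1$. For a closed conical subset $C \subseteq T^* S$ we denote by $\IndCoh_C(Y_0 \times_S Y_1)$ the subcategory defined by the condition $\xi \in C$.
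\end{notation}

A map $f : Y \rightarrow Y'$ over $S$ induces morphisms $f_* : [Y] \rightarrow [Y']$ and $f^! : [Y'] \rightarrow [Y]$ in $K(S)$. If $f$ is proper and schematic then $f_*$ is left adjoint to $f^!$, and if $f$ is quasi-smooth and schematic then $f_*$ has a left adjoint $f^*$. Indeed, these adjunctions hold after applying $\Hom([Y_0], -)$. They are compatible with exterior products, pullbacks and pushforwards in $Y_0$ \cite{IndCoh, GR, DG}, and hence with precomposition by arbitrary kernels.

\begin{proposition}\label{prop generation}
Let $Y_1, Y_2$ be smooth stacks over a smooth stack $S$, with $Y_2 \rightarrow S$ proper and schematic. Let $P = Y_1 \times_S Y_2$. Then there is a morphism
\[
\theta : [Y_1] \rightarrow \IndCoh(P) \otimes [Y_2]
\]
with a left adjoint $\theta^L$, such that for every smooth stack $Y_0$ over $S$ the following holds:
\begin{enumerate}[\normalfont (1)]
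\item The image of $\theta^L \circ -$ in $\Hom([Y_0], [Y_1])$ generates $\IndCoh_{\nu(Y_2)}(Y_0 \times_S Y_1)$.
\item Every composite $[Y_0] \rightarrow [Y_2] \rightarrow [Y_1]$ belongs to $\IndCoh_{\nu(Y_2)}(Y_0 \times_S Y_1)$.
\end{enumerate}
In particular, if $\nu(Y_1) \subseteq \nu(Y_2)$ then $[Y_1] \in \langle [Y_2] \rangle$.
\end{proposition}
\begin{proof}
Regard $P \times Y_2$ as a stack over $S$ through its second factor, so that $[P \times Y_2] = \IndCoh(P) \otimes [Y_2]$. The projection $p : P \rightarrow Y_1$ is proper. The graph $i : P \rightarrow P \times Y_2$ is a base change of the diagonal of $Y_2$, so it is affine and quasi-smooth. We set $\theta = i_* p^!$, which has the left adjoint $p_* i^*$.

Base changing to $Y_0$ and keeping the same notation, we get maps
\[
Y_0 \times_S Y_1 \xleftarrow{\ p\ } Q = Y_0 \times_S Y_1 \times_S Y_2 \xrightarrow{\ i\ } P \times (Y_0 \times_S Y_2).
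\]
The fiber of $\Sing(Q)$ at $(y_0, y_1, y_2)$ consists of the triples $(\xi_0, \xi_1, \xi_2)$ of covectors on $S$ with sum zero, such that $\xi_j$ pulls back to zero at $y_j$. The image $C$ of $\Sing(i)$ consists of those triples for which $\xi_0$ and $\xi_1$ also pull back to zero at $y_2$. The map $\Sing(p)$ sends $\xi$ to $(\xi, -\xi, 0)$. Therefore $p_* C$ is the locus where $\xi \in \nu(Y_2)$. Now (1) follows from (i) and (ii). So does (2), since convolution is the functor $p_* i^!$ applied to an exterior product.

If $\nu(Y_1) \subseteq \nu(Y_2)$, then (1) with $Y_0 = Y_1$ shows that $\theta \circ -$ is conservative on $\End([Y_1])$. Thus $\theta$ is monadic, and remark \ref{remark generated} applies.
\end{proof}

\begin{corollary}\label{coro generators}
Let $S = U/H$ with $U$ a smooth variety.
\begin{enumerate}[\normalfont (1)]
\item For every smooth stack $Y$ over $S$, the preimage of $\nu(Y)$ in $T^* U$ has dimension at most $\dim U$.
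\item $2\IndCoh(S)$ is generated by the objects $[Y]$ with $Y$ smooth and $Y \rightarrow S$ proper and schematic.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $Y$ be smooth. By generic smoothness and noetherian induction, $U$ has a finite stratification by smooth $H$-invariant subschemes $U_j$ such that the preimage of $\nu(Y)$ lies in the union of their conormal bundles. This proves (1). Let $Y'$ be the quotient by $H$ of the disjoint union of equivariant resolutions of the closures $\overline{U_j}$, chosen to be isomorphisms over $U_j$. Then $\nu(Y) \subseteq \nu(Y')$, so $[Y] \in \langle [Y'] \rangle$.

For an arbitrary $Y$, equivariant resolution provides a proper schematic surjection $p : \widetilde Y \rightarrow Y$ with $\widetilde Y$ smooth. Pullback of ind-coherent sheaves along a proper surjection is conservative \cite{GR}, so $p^! : [Y] \rightarrow [\widetilde Y]$ is monadic. Item (2) follows from remark \ref{remark generated}.
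\end{proof}

\section{The K\"unneth formula}\label{section kunneth}

We next prove theorem \ref{theo kunneth}. Exterior product defines a fully faithful enriched functor $K(F) \otimes K(S) \rightarrow K(F \times S)$. Passing to presheaves, we see that the K\"unneth functor
\[
2\IndCoh(F) \otimes 2\IndCoh(S) \rightarrow 2\IndCoh(F \times S)
\]
is fully faithful, with image generated by the objects $[Y \times Y']$ for $Y$ over $F$ and $Y'$ over $S$. We call the objects of this image \emph{decomposable}.

\begin{remark}\label{remark ordinary}
By \ref{section conventions}(d), the K\"unneth functor is obtained by applying $\Gamma(- \otimes [S])$ to the counit $\beta \Gamma [F] \rightarrow [F]$, and the functors $\Gamma(- \otimes [S])$ are jointly conservative. Hence condition (2) of theorem \ref{theo kunneth} holds if and only if $[F]$ is ordinary.

Under the self duality of $[S]$, the K\"unneth functor for $F = S$ becomes the functor $\Hom([S], \beta \Gamma [S]) \rightarrow \End([S]) = 2\IndCoh(S \times S)$ of composition with the counit. Any morphism from an ordinary object to $[S]$ factors through the counit. So an endomorphism of $[S]$ which factors through an ordinary object is decomposable.
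\end{remark}

Let $S$ be smooth. The identity of $[S]$ is the object $[\Delta]$ of $2\IndCoh(S \times S)$ given by the diagonal, and $\End([\Delta]) = \IndCoh(LS)$ with $LS = S \times_{S \times S} S$. A point of $\Sing(LS)$ consists of a point of $S$, an automorphism of it, and a covector fixed by the automorphism. Thus there is a surjection $\Sing(LS) \rightarrow T^* S$, and a closed conical subset $C \subseteq T^* S$ defines a subcategory $\IndCoh_C(LS)$.

\begin{proposition}\label{prop obstruction}
Let $S = U/H$ with $U$ a smooth variety, and let $C \subseteq T^* S$ be closed and conical. Assume that there is an endomorphism $e$ of $[\Delta]$ which factors through a decomposable object, and such that $e \circ -$ is isomorphic to the identity on $\IndCoh_C(LS)$. Then the preimage of $C$ in $T^* U$ has dimension at most $\dim U$.
\end{proposition}
\begin{proof}
By corollary \ref{coro generators}, decomposable objects are generated by the products $[Y \times Y']$ with $Y, Y'$ smooth, and proper and schematic over $S$. The functor $\Hom([\Delta], -)$ preserves colimits and tensors by $\Pr_k$. So for $w$ decomposable, $\Hom([\Delta], w)$ is generated under colimits by morphisms which factor through such products.

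Every object of $\IndCoh_C(LS)$ factors through a decomposable object. It therefore lies in the closure under colimits of the composites $[\Delta] \rightarrow [Y \times Y'] \rightarrow [\Delta]$. By proposition \ref{prop generation}(2), such a composite belongs to $\IndCoh_{\nu(Y)}(LS)$.

Let $R \rightarrow LS$ be a smooth cover by an affine scheme, and pull back all support conditions to $R$. By (i), the category $\IndCoh_C(R)$ is contained in the subcategory generated by the various $\IndCoh_{\nu(Y)}(R)$. The latter are generated by coherent sheaves (\cite{AG} section 4.3).

There is a coherent sheaf on $R$ whose singular support is exactly the preimage of $C$. To see this, stratify the reduced scheme underlying $R$ by smooth subschemes. A skyscraper sheaf has the entire fiber of $\Sing(R)$ as its singular support, and it is a perfect complex on its stratum. So the sum of the structure sheaves of the closures of the strata has full singular support, and a Koszul complex on equations for $C$ cuts it down to the desired subset.

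This sheaf is compact, so it lies in the thick subcategory generated by finitely many coherent sheaves from the categories $\IndCoh_{\nu(Y)}(R)$. Hence $C$ is contained in a finite union of sets $\nu(Y)$, and we conclude by corollary \ref{coro generators}(1).
\end{proof}

\begin{proof}[Proof of theorem \ref{theo kunneth}]
Assume (1). Let $Y \rightarrow F$ be the disjoint union of resolutions of the closures of the finitely many points of $F$. The preimage of $T^* F$ in $T^* U$ is the union of the conormal bundles to the orbits, so $\nu(Y) = T^* F$ and $\nu(Y \times Y) = T^*(F \times F)$. By proposition \ref{prop generation} we have $[\Delta] \in \langle [Y \times Y] \rangle$.

Let $Y'$ be any stack over $F \times S$. The span $F \leftarrow Y' \rightarrow S$, applied in the second variable, gives a functor $2\IndCoh(F \times F) \rightarrow 2\IndCoh(F \times S)$ which preserves colimits and tensors. It sends $[\Delta]$ to $[Y']$ and $[Y \times Y]$ to $[Y \times (Y \times_F Y')]$. Hence $[Y']$ is decomposable, which proves (2).

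Condition (3) is a special case of (2). Assume (3). Proposition \ref{prop obstruction}, with $e$ the identity, shows that the preimage of $T^* F$ in $T^* U$ has dimension at most $\dim U$. Let $U_m$ be the union of the orbits of dimension $m$. Over $U_m$ the fibers of this preimage have dimension $\dim U - m$, so $\dim U_m \leq m$. It follows that each $U_m$ consists of finitely many orbits.
\end{proof}

\begin{example}
The object $[\mathbb{A}^1]$ is not ordinary, so $2\Pr_{\IndCoh}$ is strictly larger than $2\Pr_k$. On the other hand $[B \backslash G/B]$ is ordinary, by the Bruhat decomposition.
\end{example}

\section{Construction of \texorpdfstring{$Z_G$}{ZG}}\label{section construction}

We now apply the preceding sections to the theory $\chi$. Let $\Lambda \subseteq \gfrak^*$ be closed, conical and $G$-invariant. For a closed surface $\Sigma$, a point of $\Sing(\Loc(\Sigma))$ is a local system together with a flat section of its coadjoint bundle twisted by the orientation character. The category $\IndCoh_\Lambda(\Loc(\Sigma))$ is defined by requiring this section to take values in $\Lambda$.

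Let $\Acal = \chi(S^2) = \IndCoh(\B G \times_{G/G} \B G)$. We denote by $\varepsilon : e_\Lambda \rightarrow 1$ the colocalization of the unit of $\Acal$ onto $\IndCoh_\Lambda(\Loc(S^2))$.

\begin{proposition}\label{prop hecke}
Let $\Sigma$ be a closed connected surface. Inserting $e_\Lambda$ at a ball in $\Sigma \times [0,1]$ gives the colocalization of $\IndCoh(\Loc(\Sigma))$ onto $\IndCoh_\Lambda(\Loc(\Sigma))$. Furthermore, if $a_1, \ldots, a_r$ are homogeneous generators of the augmentation ideal of $H^* \End(1) = \Sym(\gfrak[-2])^G$, then
\[
e_\Ncal = \fib(1 \rightarrow 1[a_1^{-1}]) * \cdots * \fib(1 \rightarrow 1[a_r^{-1}]).
\]
\end{proposition}
\begin{proof}
Let $\Sigma^\circ$ be the complement of an open disk in $\Sigma$. The complement of a ball in $\Sigma \times [0,1]$ is homotopy equivalent to $\Sigma^\circ$ with two disks attached along its boundary. Hence insertion is the convolution action of $\Acal$ on
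\[
\IndCoh(\Loc(\Sigma)) = \IndCoh(\Loc(\Sigma^\circ) \times_{G/G} \B G).
\]
Pulled back along $G \rightarrow G/G$, it becomes the action of $\IndCoh(\pt \times_G \pt)$ on $\IndCoh(R)$, where $R = G^n \times_G \pt$ and $n$ is the rank of $\pi_1(\Sigma^\circ)$.

The graded endomorphism ring of the unit of $\IndCoh(\pt \times_G \pt)$ is $\Sym(\gfrak[-2])$. By \cite{AG} section 5, an object of $\IndCoh(R)$ has singular support in $R \times \Lambda$ if and only if it is torsion for the resulting action of the ideal of $\Lambda$. The colocalization onto these objects is thus convolution with the product of the objects $\fib(1 \rightarrow 1[a^{-1}])$, as $a$ ranges over homogeneous generators of that ideal. The case $n = 0$ identifies this product with the pullback of $e_\Lambda$. Since singular support conditions and their colocalizations commute with smooth pullback, the first claim follows. The second follows as well, because $\Ncal$ is the zero locus of the $a_j$.
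\end{proof}

\begin{construction}
The case $\Sigma = S^2$ of proposition \ref{prop hecke} shows that $e_\Lambda * \varepsilon$ is invertible. A reflection of $S^2$ fixes the unit and acts on $\gfrak^*$ by $-1$, so it preserves $\varepsilon$. We let $\chi_\Lambda : 3\Cob \rightarrow \Tcal$ be the theory obtained by applying theorem \ref{theo localization} to $\chi$ and $e_\Lambda$. By propositions \ref{prop parts} and \ref{prop hecke} we have $\chi_\Lambda(\Sigma) = \IndCoh_\Lambda(\Loc(\Sigma))$.
\end{construction}

\begin{notation}
Let $X = \chi(\pt) = [\B G]$. We have $\End(\id_X) = 2\IndCoh(G/G)$, the identity of $\id_X$ is $[\B G]$, and the endomorphisms of the latter form $\Acal$. The complement of a ball in a cube is a cylinder on $S^2$, so the projector on $X$ is $e_\Lambda$ itself. We write $\iota : \chi_\Lambda(\pt) \rightarrow X$ and $\rho$ for the structure maps, and $E = \iota \rho$.

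Let $F = B \backslash G/B$. The span $\pt \leftarrow \B B \rightarrow \B G$ defines a morphism $b : 1 \rightarrow X$, and the reversed span defines its right adjoint $c : X \rightarrow 1$. The monad $cb$ is $[F]$ with the convolution product. The span $\B G \leftarrow \B B \rightarrow \B B \times \B B$ defines a $2$-cell $\eta : \id_X \rightarrow bc$. Its left adjoint $\eta^L$ is the reversed span, and $\eta^L \eta = [B/B]$ in $2\IndCoh(G/G)$.
\end{notation}

\begin{proposition}\label{prop borel}
Let $\Lambda = \Ncal$.
\begin{enumerate}[\normalfont (1)]
\item The morphisms $b$ and $c$ are supported.
\item Identify $T^*(G/G)$ with the stack of pairs $(g, \xi) \in G \times \gfrak^*$ such that $g$ fixes $\xi$. Then $\nu(B/B)$ is the locus where $\xi \in \Ncal$.
\end{enumerate}
\end{proposition}
\begin{proof}
The $3$-cell $1_b$ is the pushforward of the dualizing sheaf along the map
\[
\B B \rightarrow \B B \times_F \B B = (\pt \times_{G/B} \pt)/B.
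\]
Its graded endomorphisms are computed by a spectral sequence starting from $H^*(B, \Sym(\gfrak/\bfrak))$. This is a subquotient of the invariants of a maximal torus in $\bigwedge \nfrak^* \otimes \Sym(\gfrak/\bfrak)$, where $\nfrak$ is the nilradical of $\bfrak$. The weights of both $\nfrak^*$ and $\gfrak/\bfrak$ are the negative roots, so the only invariants are the constants. Hence $1_b$ has no endomorphisms of positive degree, and whiskering sends each $a_j$ to zero. By the formula for $e_\Ncal$ in proposition \ref{prop hecke}, $b$ is supported. The same computation applies to $c$.

For (2), note that $(g, \xi)$ lies in $\nu(B/B)$ if and only if some Borel subgroup contains $g$ and has Lie algebra annihilated by $\xi$. This forces $\xi \in \Ncal$. Conversely, use an invariant form to regard $\xi \in \Ncal$ as a nilpotent element of $\gfrak$, and let $g = s \exp(n)$ be the Jordan decomposition. Then $n$ and $\xi$ are commuting nilpotent elements in the Lie algebra of the connected centralizer of $s$. A Borel subgroup of this centralizer whose Lie algebra contains both of them also contains $s$, and hence $g$. Any Borel subgroup of $G$ containing it has the required properties.
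\end{proof}

\begin{proposition}\label{prop highest weight}
If $\Lambda = \Ncal$, the composite $E \rightarrow \id_X \xrightarrow{\eta} bc$ is monadic in $\End(X)$. For every $\Lambda \subseteq \Ncal$, the morphism $c \iota : \chi_\Lambda(\pt) \rightarrow 1$ is monadic in $\Tcal$.
\end{proposition}
\begin{proof}
Assume first that $\Lambda = \Ncal$. Proposition \ref{prop generation} with $S = G/G$, $Y_1 = \B G$ and $Y_2 = B/B$ gives a $3$-cell
\[
\theta : [\B G] \rightarrow \IndCoh(P) \otimes [B/B] = (\IndCoh(P) \otimes \eta^L) \circ \eta.
\]
Let $\iota' : y \rightarrow [\B G]$ be the $e_\Ncal$-part of the $2$-cell $[\B G]$, with retraction $\rho'$. We claim that $\theta \iota'$ is monadic.

Since $b$ is supported, so are $bc$ and $\eta$. Hence the source of $\theta^L$ is supported, and so is $\theta^L$. By proposition \ref{prop parts}, $\rho' \theta^L$ is then left adjoint to $\theta \iota'$. The same proposition shows that $\phi \mapsto \iota' \phi \rho'$ identifies $\End(y)$ with $\IndCoh_\Ncal(\Loc(S^2))$. The functor $\theta \circ -$ is conservative on this category, by propositions \ref{prop generation}(1) and \ref{prop borel}(2). This proves the claim.

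Proposition \ref{prop ladder} with $x = \id_X$ and $u = \eta$ now shows that $E \rightarrow bc$ is monadic. A second application, with $x = X$, $u = c$ and $v = b$, shows that $c \iota$ is monadic.

For general $\Lambda \subseteq \Ncal$ we have $e_\Ncal * e_\Lambda = e_\Lambda$, so a cell which is supported for $e_\Lambda$ is supported for $e_\Ncal$. Therefore $c \iota \circ -$ is still conservative. Since $c \iota$ has the left adjoint $\rho b$, it is monadic.
\end{proof}

\begin{proposition}\label{prop descent}
Let $\Lambda \subseteq \Ncal$. There is a symmetric monoidal functor $Z_\Lambda : 3\Cob \rightarrow 3\Pr_k$ such that $\beta Z_\Lambda = \chi_\Lambda$. Its value on the point is $\Mod_{\HH_\Lambda}(2\Pr_k)$ for an algebra $\HH_\Lambda$, with $\HH_\Ncal = \HH$. A morphism $1 \rightarrow \chi_\Lambda(\pt)$ comes from an object of $Z_\Lambda(\pt)$ if and only if its composite with $c \iota$ is ordinary.
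\end{proposition}
\begin{proof}
Write $X' = \chi_\Lambda(\pt)$, $b' = \rho b$ and $c' = c \iota$. The monad $c' b' = cEb$ is a retract of $cb = [F]$, which is ordinary by theorem \ref{theo kunneth} and remark \ref{remark ordinary}. It is therefore of the form $\beta \HH_\Lambda$ for an algebra $\HH_\Lambda$ in $2\Pr_k$. If $\Lambda = \Ncal$ then $b$ is supported, so the map of monads $cb \rightarrow c' b'$ is invertible and $\HH_\Ncal = \Gamma [F] = \HH$.

Let $\Mcal = \Mod_{\HH_\Lambda}(2\Pr_k)$. The forgetful functor $\Mcal \rightarrow 2\Pr_k$ is a monadic morphism in $3\Pr_k$ with monad $\HH_\Lambda$. Its image under $\beta$ is monadic with monad $c' b'$. By proposition \ref{prop highest weight} we obtain an equivalence $\beta \Mcal = X'$ which is compatible with the two adjunctions.

For $m, n \geq 0$ consider the functor
\[
\Hom(X'^{\otimes m}, X'^{\otimes n}) \rightarrow \Wcal, \qquad f \mapsto c'^{\otimes n} \circ f \circ b'^{\otimes m}.
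\]
It preserves colimits and has a left adjoint. It is conservative because $\id_{X'} = |(b' c')^{\bullet + 1}|$. It therefore identifies its source with the $(\beta \HH_\Lambda^{\otimes n}, \beta \HH_\Lambda^{\otimes m})$-bimodules in $\Wcal$. In the same way $\Hom(\Mcal^{\otimes m}, \Mcal^{\otimes n})$ consists of bimodules in $2\Pr_k$. These identifications are $2\Pr_k$-linear, so they also account for the higher cells. Since $2\Pr_k \rightarrow \Wcal$ is fully faithful, so is
\[
\beta : \Hom(\Mcal^{\otimes m}, \Mcal^{\otimes n}) \rightarrow \Hom(X'^{\otimes m}, X'^{\otimes n}),
\]
and its image consists of those $f$ for which $c'^{\otimes n} f b'^{\otimes m}$ is ordinary. The case $(m, n) = (0, 1)$ is the last assertion of the statement.

Form the fiber product $3\Cob \times_\Tcal 3\Pr_k$ using $\chi_\Lambda$ and $\beta$. Let $\Bcal'$ be its full symmetric monoidal subcategory on the tensor powers of the object $(\pt, \Mcal)$. The projection $\Bcal' \rightarrow 3\Cob$ is essentially surjective, and it is fully faithful on each Hom by the previous paragraph. We claim that every $1$-cell is in its image.

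Every one dimensional cobordism is a composite of disjoint unions of permutations, caps and cups, so it is enough to treat the cap and the cup. By theorem \ref{theo localization}(2),
\[
\chi_\Lambda(\mathrm{cap}) \circ (b' \otimes b') = \chi(\mathrm{cap})' \circ (Eb \otimes Eb),
\]
where $\chi(\mathrm{cap})'$ is a retract of $\chi(\mathrm{cap})$. This object is a retract of $\chi(\mathrm{cap}) \circ (b \otimes b) = [F]$, and hence it is ordinary. Similarly $(c' \otimes c') \circ \chi_\Lambda(\mathrm{cup})$ is a retract of $[F]$. This proves the claim.

Thus $\Bcal' \rightarrow 3\Cob$ is a symmetric monoidal equivalence. We define $Z_\Lambda$ to be the composite of its inverse with the projection to $3\Pr_k$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo lambda}]
Proposition \ref{prop descent} shows that (1) implies (2), and (2) clearly implies (3). Assume (3), and let $S = G/G$. The object $\chi_\Lambda(S^1)$ is an ordinary $e_\Lambda$-part of $\chi(S^1) = [S]$. By remark \ref{remark ordinary}, the corresponding $e_\Lambda$-part of $\id_{[S]} = [\Delta]$ is decomposable. The projector $e$ on $[S]$ is an endomorphism of $[\Delta]$ which factors through this part.

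We have $LS = \Loc(S^1 \times S^1)$, and $e$ is obtained by inserting $e_\Lambda$ in a solid torus. Composition in $\End([\Delta])$ is the pull-push along local systems on the product of $S^1$ with a pair of pants. So $e \circ -$ is the insertion of $e_\Lambda$ in $(S^1 \times S^1) \times [0,1]$. By proposition \ref{prop hecke} it is the identity on $\IndCoh_C(LS)$, where $C \subseteq T^* S$ is the locus $\xi \in \Lambda$. Proposition \ref{prop obstruction} gives
\[
\dim \lbrace (g, \xi) \in G \times \Lambda : g \text{ fixes } \xi \rbrace \leq \dim G.
\]

Over the union $\Lambda_m$ of the $m$-dimensional orbits in $\Lambda$, the fibers of this set have dimension $\dim G - m$. So $\dim \Lambda_m \leq m$, and $\Lambda$ has finitely many orbits. A homogeneous invariant polynomial of positive degree then takes finitely many values on the cone $\Lambda$, and must vanish on it. Hence $\Lambda \subseteq \Ncal$.
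\end{proof}

\begin{proof}[Proof of theorem \ref{theo main}]
Let $Z_G = Z_\Ncal$. Items (1) and (3) have been established. For (4), theorem \ref{theo localization} shows that $Z_G(M)$ is the value on $e_\Ncal$ of the colimit preserving functor attached by $\chi$ to the complement of a ball in $M$. This functor sends $1$ to $\chi(M) = R\Gamma(\Loc(M), \omega)$, so the claim follows from the formula for $e_\Ncal$ in proposition \ref{prop hecke}.

It remains to prove (2). By proposition \ref{prop parts}, $Z_G(S^1) = \Gamma \chi_\Ncal(S^1)$ is the full subcategory of supported objects in $2\IndCoh(G/G)$. Consider the continuous functor
\[
\tr : \End(X) \rightarrow \Wcal, \qquad f \mapsto \chi(\mathrm{cap}) \circ (f \otimes \id) \circ \chi(\mathrm{cup}).
\]
It sends $\id_X$ with its projector to $\chi(S^1)$ with its projector, so $\tr(E) = \chi_\Ncal(S^1)$. It also sends $bc$ to $[F]$.

By proposition \ref{prop highest weight}, the morphism $\tr(E) \rightarrow [F]$ is monadic. Since $\eta^L$ is supported, the left adjoint is given by $\tr(\eta^L)$, which is the span
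\[
B \backslash G/B \leftarrow G/_{\ad} B \rightarrow G/G.
\]
Applying $\Gamma$, we find that the pull-push functor $2\IndCoh(F) \rightarrow 2\IndCoh(G/G)$ takes values in $Z_G(S^1)$, and that its image generates $Z_G(S^1)$ under colimits.

By corollary \ref{coro generators}, $2\IndCoh(F)$ is generated by the objects $[V/(B \times B)]$ with $V$ a smooth scheme mapping equivariantly to $G$. Pull-push sends such an object to $[V/_{\ad} B]$. A covector on $G$ which pulls back to zero at a point of $V$ annihilates the tangent space to a coset of $B$, and so it is nilpotent. Thus $\nu(V/_{\ad} B) \subseteq \nu(B/B)$ by proposition \ref{prop borel}(2), and $[V/_{\ad} B] \in \langle [B/B] \rangle$ by proposition \ref{prop generation}. The case $V = B$ gives $[B/B]$ itself. We conclude that $Z_G(S^1) = \langle [B/B] \rangle$, which is the $2$-category of modules over $\End([B/B]) = \Hcal_\aff$.
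\end{proof}

\begin{proof}[Proof of corollary \ref{coro spherical}]
The boundary condition in question is $\rho \circ [U/G]$, where $[U/G] : 1 \rightarrow X$ is given by the span $\pt \leftarrow U/G \rightarrow \B G$. Since $c$ is supported, its composite with $c \iota$ is $c \circ [U/G] = [U/B]$. By proposition \ref{prop descent} it comes from $Z_G(\pt)$ if and only if $[U/B]$ is ordinary, and the module is then $\Gamma [U/B]$. By theorem \ref{theo kunneth} and remark \ref{remark ordinary}, this happens if and only if $B$ has finitely many orbits on $U$. The latter condition is equivalent to sphericity \cite{Brion}.
\end{proof}

We end with two consequences of the existence of $Z_G$.

\begin{corollary}
The Hochschild homology and the center of the monoidal $2$-category $\HH$ are both equivalent to $\Mod_{\Hcal_\aff}(\Pr_k)$. In particular, the $2$-category of modules over the affine Hecke category has an $E_2$-monoidal structure.
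\end{corollary}
\begin{proof}
The Hochschild homology of $\HH$ is the trace of the identity of $\Mod_\HH(2\Pr_k)$, which is $Z_G(S^1)$. The center is the $2$-category of endomorphisms of this identity, or equivalently of $Z_G(\mathrm{cup})$. The cap is right adjoint to the cup in $3\Cob$, so this is again $Z_G(S^1)$.
\end{proof}

\begin{example}
Let $\Sigma$ be a connected surface with $n \geq 1$ boundary circles, regarded as a cobordism to the empty manifold. By theorem \ref{theo localization}(2), the value of $Z_G(\Sigma)$ on $n$ copies of the regular module $[B/B]$ is an $e_\Ncal$-part of
\[
\IndCoh(\Loc(\Sigma) \times_{(G/G)^n} (B/B)^n).
\]
The projector is trivial here, since the ball can be moved to a collar of the boundary and $[B/B]$ is supported. So $Z_G$ attaches to a surface with boundary the category of ind-coherent sheaves on parabolic local systems. This is the ind-completion of the category whose gluing is studied in \cite{Gluing}.
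\end{example}

\begin{thebibliography}{BZSV24}

\bibitem[AG15]{AG} D. Arinkin and D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. \textbf{21} (2015), 1--199.

\bibitem[Ber19]{Beraldo} D. Beraldo, \emph{The topological chiral homology of the spherical category}, J. Topol. \textbf{12} (2019).

\bibitem[Bri86]{Brion} M. Brion, \emph{Quelques propri\'et\'es des espaces homog\`enes sph\'eriques}, Manuscripta Math. \textbf{55} (1986).

\bibitem[BZFN10]{BZFN} D. Ben-Zvi, J. Francis and D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BZGO20]{BZGO} D. Ben-Zvi, S. Gunningham and H. Orem, \emph{Highest weights for categorical representations}, Int. Math. Res. Not. (2020).

\bibitem[BZN18]{Betti} D. Ben-Zvi and D. Nadler, \emph{Betti geometric Langlands}, Proc. Sympos. Pure Math. \textbf{97.2} (2018), 3--41.

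\bibitem[BZN21]{Gluing} D. Ben-Zvi and D. Nadler, \emph{Betti spectral gluing}, Adv. Math. \textbf{380} (2021), arXiv:1602.07379.

\bibitem[BZN25]{Potent} D. Ben-Zvi and D. Nadler, \emph{Potent categorical representations}, arXiv:2510.07482.

\bibitem[BZNP17]{BZNP} D. Ben-Zvi, D. Nadler and A. Preygel, \emph{A spectral incarnation of affine character sheaves}, Compos. Math. \textbf{153} (2017).

\bibitem[BZSV24]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[DG13]{DG} V. Drinfeld and D. Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[DT25]{DT} G. Dhillon and J. Taylor, \emph{Tame local Betti geometric Langlands}, arXiv:2501.14157.

\bibitem[EY19]{EY} C. Elliott and P. Yoo, \emph{A physical origin for singular support conditions in geometric Langlands theory}, Comm. Math. Phys. \textbf{368} (2019).

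\bibitem[Gai13]{IndCoh} D. Gaitsgory, \emph{Ind-coherent sheaves}, Mosc. Math. J. \textbf{13} (2013).

\bibitem[GJF19]{GJF} D. Gaiotto and T. Johnson-Freyd, \emph{Condensations in higher categories}, arXiv:1905.09566.

\bibitem[GLC24]{GLC} D. Gaitsgory, S. Raskin et al., \emph{Proof of the geometric Langlands conjecture I--V}, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem[GR17]{GR} D. Gaitsgory and N. Rozenblyum, \emph{A study in derived algebraic geometry, Vol. I}, Amer. Math. Soc., 2017.

\bibitem[Hau18]{Haugseng} R. Haugseng, \emph{Iterated spans and classical topological field theories}, Math. Z. \textbf{289} (2018).

\bibitem[Hay85]{Hayashi} S. Hayashi, \emph{Adjunction of semifunctors: categorical structures in nonextensional lambda calculus}, Theoret. Comput. Sci. \textbf{41} (1985).

\bibitem[KW07]{KW} A. Kapustin and E. Witten, \emph{Electric-magnetic duality and the geometric Langlands program}, Commun. Number Theory Phys. \textbf{1} (2007).

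\bibitem[Lur17]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Ste20]{Pres} G. Stefanich, \emph{Presentable $(\infty,n)$-categories}, arXiv:2011.03035.

\bibitem[Ste25]{Categorification} G. Stefanich, \emph{Categorification of sheaf theory}, arXiv preprint, November 2025.

\end{thebibliography}

\end{document}
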